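\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cores}{cor}

\begin{document}

\title[Cyclic splitting fields]
{Cyclic splitting fields of division algebras over discretely valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a complete discretely valued field of residue characteristic
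$p>0$. We show that every central simple $K$-algebra of $p$-power degree
is similar to a cyclic algebra if and only if $K$ has characteristic $p$
or its residue field is perfect. Thus Albert's theorem on $p$-algebras
never lifts to mixed characteristic when the residue field is imperfect.
As a consequence, we obtain division algebras with no cyclic splitting
field, of any degree, over $C_2$ fields such as $\Q_p^{\rm nr}(x)$, and over
the fraction field of every Noetherian local domain of mixed
characteristic and dimension at least two.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field and $D$ a central division algebra over $F$. Some
matrix ring over $D$ is a cyclic algebra precisely when $D$ is split by a
cyclic extension of $F$. This is much weaker than asking that $D$ itself
be cyclic, since the degree of the splitting field is not prescribed.
Over local and global fields all division algebras are cyclic. In
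characteristic $p$ there are noncyclic division algebras of $p$-power
degree, but Albert proved that all of them have cyclic splitting fields
(\cite[Chapter VII, Theorem 31]{A}).

Algebras without cyclic splitting fields do exist. The standard examples
are tensor products of two symbol algebras over
$\mathbf{C}((t_1))\cdots((t_4))$ (cf. \cite{TA}). One can also use a
character of a residue field which does not lift, together with a Brauer
class of that residue field. This is the mechanism behind the noncrossed
products of Brussel over $\Q(t)$ (\cite{B}) and of Brussel, McKinnie and
Tengan over $p$-adic curves (\cite{BMT}). These constructions use tame
ramification, and the fields have cohomological dimension at least three.

In dimension two there are several positive results. Over the fraction
field of a two dimensional excellent strictly henselian domain, division
algebras of degree prime to the residue characteristic are cyclic
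(\cite{FS}, \cite{CTOP}). Over function fields of complex surfaces,
algebras of period $5$ are cyclic (\cite[Corollary C]{BV}). Auel, Brussel,
Garibaldi and Vishne (\cite[Section 2]{ABGV}) ask about the Galois
splitting fields of algebras over fields of dimension two and, following
Amitsur (\cite{Am}), about abelian splitting fields over specific fields.
As far as we know, it has remained open whether a cyclic splitting field
always exists over a $C_2$ field, over a two dimensional local field, or
over a two dimensional strictly henselian field.

The answer is negative in all three cases. We prove the following
(see Corollaries \ref{complete}, \ref{c2} and \ref{noeth}):

\begin{theorem}\label{intro1}
Let $p$ be a prime.

$\bullet$ Let $K$ be a complete discretely valued field of residue
characteristic $p$. Every $p$-primary class in $\Br(K)$ has a cyclic
splitting field if and only if ${\rm char}(K)=p$ or the residue field of
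$K$ is perfect.

$\bullet$ Let $F$ be the function field of a curve over a finite extension
of $\Q_p^{\rm nr}$, or the fraction field of a Noetherian local domain of
mixed characteristic $(0,p)$ and dimension at least two. Then some
$p$-primary class in $\Br(F)$ has no cyclic splitting field.
\end{theorem}

All the examples come from one explicit sequence of classes
(\ref{main}):

\begin{theorem}\label{intro2}
For each prime $p$ there are $p$-primary classes
$\alpha_r\in\Br(\Q(x))$, $r\geq1$, with the following property. Let $F$ be
a field containing $\Q(x)$, with a discrete valuation of residue
characteristic $p$. Suppose that $x$ is a unit whose residue is not a
$p^{\rm th}$ power. Then:

$\bullet$ for all sufficiently large $r$, no cyclic extension of $F$ splits
$\alpha_r$;

$\bullet$ if $p$ is odd and is a parameter of $F$, this holds for all
$r\geq3$.

For odd $p$, the class $\alpha_r$ is killed by $p^r$.
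\end{theorem}

\noindent\textbf{Remark}: Our algebras become tensor products of two cyclic
algebras over $\Q_p^{\rm nr}(x)$. We do not settle Amitsur's question
whether an \emph{abelian} splitting field always exists. The method also
says nothing about complex surfaces, whose function fields have no
discrete valuation of mixed characteristic.

\medskip

The proof runs as follows. We reduce to a complete field $K$ whose residue
field is separably closed with a $p$-basis $\{\bar t\}$, and put
$\theta=t\,d/dt$. For large $N$ we construct a homomorphism
$$\eta:\Br(K)[p^N]\longrightarrow K/p^{N-C}\OO_K,$$
with $C$ independent of $N$. It sends a cyclic class $(\chi,g)$ to
$a\,\theta g/g$, where $\theta a\equiv0$ (\ref{symbol}). The value of $\eta$
on $\alpha_r$ is a combination of two logarithmic derivatives whose
coefficients are not proportional over $\Q_p$. The Cartier operator shows
that such a combination is not of the form $a\,\theta g/g$, however large
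$N$ is (\ref{key}).

The formula for $\eta$ is modelled on the explicit reciprocity laws of Sen
and Kato (\cite{Sen}, \cite{K2}). The idea that cyclic extensions of large
$p$-power degree are close to constant ones, expressed here by
$\theta a\equiv 0$, goes back to Miki, Hyodo and Kurihara
(\cite{Mi}, \cite{H}, \cite{Ku}).

\section{Preliminaries}

This section fixes the notation and defines the classes $\alpha_r$. We fix
a prime $p$ and primitive $p^N$-th roots of unity $\zeta_N$ with
$\zeta_{N+1}^p=\zeta_N$. Valuations $v$ are normalized by $v(p)=1$, and a
bar denotes the residue class.

\subsection{Cyclic algebras and Kummer characters}

For a field $K$, $\chi\in H^1(K,\Q/\Z)$ and $g\in K^\times$, let
$(\chi,g)\in\Br(K)$ be the class of the corresponding cyclic algebra. A
$p$-primary class has a cyclic splitting field if and only if it equals
$(\chi,g)$ for some $\chi$ of $p$-power order and some $g$.

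Let $L$ be a field containing $\zeta=\zeta_N$. For $f\in L^\times$, the
Kummer character $\langle f\rangle_N$ sends $\sigma$ to $i/p^N$, where
$\sigma(f^{1/p^N})=\zeta^if^{1/p^N}$. If $\gamma$ is an automorphism of $L$
with $\gamma\zeta=\zeta^c$, then
\begin{equation}\label{twist}
\gamma_*\langle f\rangle_N=c^{-1}\langle\gamma f\rangle_N .
\end{equation}
By the Merkurjev--Suslin theorem (\cite{MS}), the map
$\{f,g\}\mapsto(\langle f\rangle_N,g)$ is an isomorphism
$K_2(L)/p^N\to\Br(L)[p^N]$.

The next lemma is a form of the known description of generic cyclic
extensions (cf. \cite{Mi}, \cite[Section 2]{S}).

\begin{lemma}\label{cores}
Let $K$ be a field of characteristic zero and $L=K(\zeta_N)$. Suppose that
$\Gamma=\Gal(L/K)$ is generated by an element $\gamma$ with
$\gamma\zeta_N=\zeta_N^c$, where $c$ is an integer with
$v(c^{|\Gamma|}-1)=N$. Then every character of $K$ killed by $p^N$ is of the
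form $\cores_{L/K}\langle f\rangle_N$ with $f\in L^\times$.
\end{lemma}

\begin{proof}
Let $m=c^{|\Gamma|}-1$ and $S=R_{L/K}\mathbf{G}_m$. In $\Z[\Gamma]$ we have
$m=(c-\gamma)\nu$ for some $\nu$. Let $A$ be the kernel of the isogeny
$c-\gamma$ of $S$. Since $H^1(K,S)=0$, the connecting map $S(K)\to H^1(K,A)$
is onto. It factors through $\nu:H^1(K,S[m])\to H^1(K,A)$, which is
therefore onto.

A geometric point of $A$ is a function $y:\Gamma\to\mu_m$ with
$y(\rho\gamma)=y(\rho)^c$, and the Galois action is
$(\sigma y)(\rho)=\sigma(y(\sigma^{-1}\rho))$. Hence the $p$-primary part of
$A$ is $\Z/p^N$ with trivial action. The $p$-primary part of $S[m]$ is the
module induced from $\mu_{p^N}\simeq\Z/p^N$ over $L$. Every equivariant map
from this module to $\Z/p^N$ is a multiple of the trace. Thus
$\cores:H^1(L,\Z/p^N)\to H^1(K,\Z/p^N)$ is onto.
\end{proof}

\subsection{The classes $\alpha_r$}\label{classes}

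Let $E$ be a quadratic number field in which $p$ is inert, and $E_p$ its
completion at $p$. Choose an algebraic integer $\omega\in E$ with
$\bar\omega\notin\F_p$, and let $\omega'$ be its conjugate. Let $d$ be a
generator of $\F_{p^2}^\times$ and put $b=1+d^{-1}$. Then $b\neq0,1$ and
$d^{2p}\neq d^2$.

Let $[b]\in E_p$ be the Teichm\"uller lift of $b$. For $N\geq1$, let
$\beta_N$ be the root of unity of order prime to $p$ with
$\beta_N^{p^{N-1}}=[b]$, and set
$$\chi_{b,N}=\cores_{E_p(\zeta_N)/E_p}\langle\beta_N-\zeta_N\rangle_N .$$
The norm of $\beta_{N+1}-\zeta_{N+1}$ to $E_p(\zeta_N)$ is
$\beta_N-\zeta_N$. Hence $p\chi_{b,N+1}=\chi_{b,N}$. The conjugate of
$\chi_{b,N}$ over $\Q_p$ is the character $\chi_{b^p,N}$ defined in the same
way from $b^p$.

By the Grunwald--Wang theorem (\cite[Chapter X]{AT}), $\chi_{b,r}$ is the
restriction of a character $\chi_r$ of $E$ of $p$-power order, which can be
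chosen to be killed by $p^r$ if $p$ is odd. We define
$$\alpha_r=\cores_{E(x)/\Q(x)}(\chi_r,x-\omega)\in\Br(\Q(x)).$$
Over any field containing $E_p(x)$ we have
\begin{equation}\label{alpha}
\alpha_r=(\chi_{b,r},x-\omega)+(\chi_{b^p,r},x-\omega'),
\qquad p\,\alpha_{r+1}=\alpha_r .
\end{equation}
We shall also need the elements
$$a_b=\frac{p}{1-[b]^p}-\frac1{1-[b]}\in E_p$$
and $a_{b^p}$. Their residues are $d$ and $d^p$.

\section{Logarithmic derivatives -- Cohen rings}

In this section we show that a certain residue class cannot be the leading
term of a logarithmic derivative.

\begin{notation}\label{cohen}
Let $\OO$ be a complete discrete valuation ring of characteristic zero with
parameter $p$, fraction field $K_0$ and residue field $\kk$. Suppose that
$\kk$ is separably closed and $[\kk:\kk^p]=p$. Fix $t\in\OO$ with
$\bar t\notin\kk^p$. The field $\kappa=\bigcap_n\kk^{p^n}$ is algebraically
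closed, and $\OO$ contains $W=W(\kappa)$. Let $k_0$ be the fraction field of
$W$, and fix an embedding $E_p\subset k_0$.
\end{notation}

Since $\{\bar t\}$ is a $p$-basis, $\OO/p^n$ is formally \'etale over
$(\Z/p^n)[t]$. So $\OO$ has a unique derivation $\theta$ with $\theta t=t$,
and a unique lift $\varphi$ of Frobenius with $\varphi(t)=t^p$. We have
$\theta W=0$ and $\theta\varphi=p\varphi\theta$. Every $y\in K_0$ is uniquely
of the form $\sum_{i=0}^{p-1}\varphi(y_i)t^i$, and $y\in\OO$ if and only if
all $y_i\in\OO$. Put $\psi(y)=y_0$. Then $\psi\varphi$ is the identity. The
map induced by $\psi$ on $\kk$ is the Cartier operator, and satisfies
$\psi(y^pz)=y\psi(z)$.

Part (c) below is a form of Dwork's congruence.

\begin{lemma}\label{dwork}
Let $m\geq0$.
\begin{itemize}
\item[(a)] $\psi\theta=p\,\theta\psi$.
\item[(b)] If $y\in\OO$ and $\theta y\in p^m\OO$, then $\bar y\in\kk^{p^m}$.
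\item[(c)] If $g\in\OO^\times$, then
$\psi^{m+1}(\theta g/g)\equiv\psi^m(\theta g/g)$ modulo $p^{m+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\theta y=\sum_i\varphi(p\theta y_i+iy_i)t^i$, which gives (a).
Suppose that $\theta y\in p^m\OO$ with $m\geq1$. Then $y_i\in p\OO$ for
$i\neq0$ and $\theta y_0\in p^{m-1}\OO$. So $\bar y=\bar y_0^{\,p}$, and (b)
follows by induction.

For (c), let $u=p^{-1}\log(\varphi(g)/g^p)\in\OO$. Then
$\theta u=\varphi(\theta g/g)-\theta g/g$. Apply $\psi^{m+1}$ and use (a).
\end{proof}

Let $\omega_1,\omega_2\in W$ have distinct residues, and put
\begin{equation}\label{w}
w=a_b\frac{t}{t-\omega_1}+a_{b^p}\frac{t}{t-\omega_2}\in\OO .
\end{equation}

\begin{lemma}\label{ratio}
For every $m\geq0$, the element $\psi^m\bar w$ is nonzero and
$\psi^{m+1}\bar w/\psi^m\bar w\notin\kk^p$.
\end{lemma}

\begin{proof}
By (\ref{dwork})(c), $\psi$ fixes the residues of $t/(t-\omega_i)$. Since
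$d^{1/p}=d^p$, the operator $\psi$ interchanges the two coefficients $d$ and
$d^p$ of $\bar w$. Thus $\psi^m\bar w\neq0$, and the ratio in question is
$$\left(\frac{d^p+dq}{d+d^pq}\right)^{\pm1},\qquad\text{where }
q=\frac{\bar t-\bar\omega_1}{\bar t-\bar\omega_2}.$$
As $d^{2p}\neq d^2$, it generates $\kappa(\bar t)$ over $\kappa$. Since
$\kappa\subset\kk^p$ and $\bar t\notin\kk^p$, it is not in $\kk^p$.
\end{proof}

\begin{prop}\label{key}
Let $g,h\in\OO^\times$, $y\in K_0$ and $j\in\Z$ satisfy
$\theta g/g+\theta y=p^jh$. Let $m\geq\max(0,j)$ be an integer with
$p^my\in p^{j+1}\OO$. Then $\bar h/\bar w\notin\kk^{p^{m+2}}$.
\end{prop}

\begin{proof}
By (\ref{dwork})(a) and (c), $\psi^{m+1}-\psi^m$ sends both $\theta y$ and
$\theta g/g$ into $p^{j+1}\OO$. Hence $\psi^{m+1}\bar h=\psi^m\bar h$. If
$\bar h=\varepsilon^{p^{m+2}}\bar w$ with $\varepsilon\in\kk^\times$, this
reads
$\varepsilon^p\,\psi^{m+1}\bar w=\varepsilon^{p^2}\psi^m\bar w$,
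which contradicts (\ref{ratio}).
\end{proof}

\section{Brauer classes -- complete discretely valued fields}

We now construct the homomorphism $\eta$. The essential point is that the
loss of precision does not depend on $N$.

\begin{notation}\label{fields}
Keep (\ref{cohen}). Let $k/k_0$ be a finite extension with parameter $\pi$,
and let $K=kK_0$. Then $\OO_K=\OO_k\otimes_W\OO$ has parameter $\pi$ and
residue field $\kk$. We assume one of the following:

(U) $p$ is odd and $k=k_0$;

(R) $k$ contains $\zeta_1$, and also $\zeta_2$ if $p=2$.

In case (U), let $c>0$ be a primitive root modulo $p^2$ and let $N\geq2$. In
case (R), let $c-1$ be the number of roots of unity of $p$-power order in
$k$, and let $N$ be sufficiently large. Put $\zeta=\zeta_N$, $l=k(\zeta)$ and
$L=K(\zeta)$. The group $\Gamma=\Gal(L/K)=\Gal(l/k)$ is generated by
$\gamma:\zeta\mapsto\zeta^c$, and the hypothesis of (\ref{cores}) holds.
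\end{notation}

\subsection{A differential symbol}

Let $\varpi$ be a parameter of $l$, so that $\OO_l=W[\varpi]$ and
$\OO_L=\OO[\varpi]$. Write $\zeta=Z(\varpi)$ with $Z\in W[T]$. In case (U) we
take $\varpi=\zeta-1$ and $Z=1+T$. Extend $\theta$ to $L$ by $\theta l=0$.

The different of $l/k_0$ is divisible by that of $k_0(\zeta)/k_0$, hence by
$p^{N-1}$. Therefore $\partial=\varpi\,d/d\varpi$ is a well-defined
$\OO$-linear derivation of
$$R=\OO_L/p^{N-1}\OO_L,$$
and it commutes with $\theta$. For $f=\varpi^nu$ with $u\in\OO_L^\times$, put
$$\lambda(f)=n+\partial u/u,\qquad \mu(f)=\theta f/f .$$
These are homomorphisms $L^\times\to R$. For nonzero $f\in\OO_L$ we have
$\partial f=f\lambda(f)$ and $\theta f=f\mu(f)$. Define
$$s(f,g)=\lambda(f)\mu(g)-\mu(f)\lambda(g).$$

\begin{lemma}\label{steinberg}
The map $s$ defines a homomorphism $K_2(L)\to R$. Moreover, with
$J=\lambda(\gamma\varpi)$, we have
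$$\partial(\gamma y)=J\gamma(\partial y),\qquad
\lambda(\gamma f)=J\gamma(\lambda(f)),\qquad
s(\gamma f,\gamma g)=J\gamma(s(f,g)).$$
\end{lemma}

\begin{proof}
The map $s$ is bimultiplicative and alternating, and $s(f,-f)=0$. Suppose
that $f\in\OO_L$ and $1-f$ is a unit. Then the pair
$(\lambda(1-f),\mu(1-f))$ is $-f/(1-f)$ times $(\lambda(f),\mu(f))$, so
$s(f,1-f)=0$. If $f\in\OO_L$ and $1-f$ is not a unit, we interchange $f$ and
$1-f$. If $f\notin\OO_L$, we use $1-f=-f(1-f^{-1})$.

The first formula is the chain rule. It gives the second one for units, and
the second one holds for $\varpi$ by the definition of $J$. The third
follows because $\theta$ commutes with $\gamma$.
\end{proof}

\subsection{Estimates for the trace}

Let $z=\varpi Z'(\varpi)/\zeta\in\OO_l$, a lift of $\lambda(\zeta)$. The next
proof shows that $z\neq0$. For $y\in\OO_L$, put
$$\tau(y)=p^{1-N}\Tr_{L/K}(y/z)\in K .$$
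This map is $\OO_K$-linear and commutes with $\theta$.

\begin{prop}\label{estimates}
There is an integer $C\geq1$, independent of $N$, such that $\tau$ induces a
map $R\to K/p^{N-C}\OO_K$ and, for all $y\in R$ and $g\in K^\times$, the
induced map satisfies
\begin{itemize}
\item[(a)] $\tau(J\gamma y)=c\,\tau(y)$,
\item[(b)] $\tau(y\lambda(g))=0$,
\item[(c)] $\tau(\partial y)=0$.
\end{itemize}
In case (U) one can take $C=1$.
\end{prop}

\begin{proof}
\emph{Case (U).} Here $z=\varpi/\zeta$. The trace of $\OO_L$ to
$K(\zeta_1)$ is $p^{N-1}\OO[\zeta_1]$, and the different of $K(\zeta_1)/K$ is
generated by $(\zeta_1-1)^{p-2}$. Since $p\geq3$, we get
\begin{equation}\label{trace}
\Tr_{L/K}\big((\zeta_1-1)^{-1}\OO_L\big)\subset p^{N-1}\OO .
\end{equation}
As $z$ divides $\zeta_1-1$, we have $\tau(\OO_L)\subset\OO$. So $\tau$ induces
a map $R\to\OO/p^{N-1}\OO$.

Write $(1+T)^c-1=TG(T)$. Then
$$J=1+\frac{\varpi G'(\varpi)}{G(\varpi)}
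=\frac{c\zeta^{c-1}}{G(\varpi)}=\frac{cz}{\gamma z},$$
which proves (a).

Since $\lambda(\OO^\times)=0$, it suffices to prove (b) for $g=p$. Let $\Phi$
be the $p^N$-th cyclotomic polynomial and $n$ its degree. Write
$\Phi(1+T)=T^n+pH(T)$, with $H\in\Z[T]$ and $H(0)=1$. Then
$p=-\varpi^n/H(\varpi)$, so $\lambda(p)$ is the class of
$$n-\varpi H'(\varpi)/H(\varpi)=\varpi^{1-n}\Phi'(\zeta).$$
Since $\zeta\Phi'(\zeta)=p^N/(\zeta_1-1)$, this is a unit times
$zp^{N-1}/(\zeta_1-1)$. Now (b) follows from \eqref{trace}.

Finally, $\tau(\partial\zeta^i)=ip^{1-N}\Tr_{L/K}(\zeta^i)$. The trace is
divisible by $p^{N-1}$, and it vanishes unless $p^{N-1}$ divides $i$. This
proves (c).

\smallskip
\emph{Case (R).} Below, $C_1,C_2,\dots$ denote integers which depend only on
$k$. Let $P\in W[T]$ be the minimal polynomial of $\pi$ and
$D=v(P'(\pi))$. Since $l=k_0(\zeta)(\pi)$, the different of $l/k_0(\zeta)$
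has valuation at most $D$. It is the annihilator of
$\Omega^1_{\OO_l/W[\zeta]}$, so it is generated by $Z'(\varpi)$ together with
the different of $l/k_0$. For $N>D+1$ we conclude that $v(z)\leq D+1$. The
different of $l/k$ has valuation at least $N-1-D$. Hence
\begin{equation}\label{bounded}
\tau(\OO_L)\subset p^{-C_1}\OO_K .
\end{equation}

Taking $f=\zeta$ in (\ref{steinberg}) gives $cz=J\gamma z$ in $R$. So for a
lift of $J$ to $\OO_L$ we have $J/z-c/\gamma z\in p^{N-C_2}\OO_L$. Together
with \eqref{bounded}, this proves (a) modulo $p^{N-C_3}$.

Applying $\partial$ to $P(\pi)=0$ gives $P'(\pi)\pi\lambda(\pi)=0$ in $R$.
Hence $\lambda(\pi)\in p^{N-C_4}R$. Since $\OO_K=\OO[\pi]$, it follows that
$\lambda(K^\times)\subset p^{N-C_4}R$. This proves (b) modulo $p^{N-C_5}$.

For (c) we use a theorem of Tate (\cite[\S3.1, Proposition 7]{T}): if
$\gamma$ generates the group of a totally ramified $\Z_p$-extension of $k$,
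and $c$ is a principal unit which is not a root of unity, then $\gamma-c$
has a bounded inverse on the completion of that extension. We apply this to
the cyclotomic $\Z_p$-extension. The inverse preserves the finite
dimensional subspace $l$, so $p^{C_6}\OO_L\subset(\gamma-c)\OO_L$. By (a)
and (\ref{steinberg}), $\tau\partial$ kills $(\gamma-c)R$ modulo
$p^{N-C_3}$. This proves (c) modulo $p^{N-C_3-C_6}$. It remains to take $C$
large enough.
\end{proof}

\subsection{The value on cyclic algebras}

\begin{theorem}\label{symbol}
With notation as in (\ref{fields}) and (\ref{estimates}), there is a
homomorphism
$$\eta:\Br(K)[p^N]\to K/p^{N-C}\OO_K$$
with the following property. For every character $\chi$ of $K$ killed by
$p^N$, there is an $a\in K$ such that $\theta a\in p^{N-C}\OO_K$ and
$$\eta(\chi,g)=a\,\theta g/g\qquad\text{for all }g\in K^\times .$$
For the restrictions of $\chi_{b,N}$ and $\chi_{b^p,N}$, one can take
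$a=a_b$ and $a=a_{b^p}$ respectively.
\end{theorem}

\begin{proof}
By (\ref{steinberg}) and the Merkurjev--Suslin theorem, there is a
homomorphism on $\Br(L)[p^N]$ which sends $(\langle f\rangle_N,g)$ to
$\tau(s(f,g))$. It is $\Gamma$-invariant by \eqref{twist},
(\ref{steinberg}) and (\ref{estimates})(a).

By a theorem of Kato (\cite{K1}), a complete discretely valued field of
characteristic zero whose residue field $\kk$ is separably closed with
$[\kk:\kk^p]=p$ has cohomological $p$-dimension $2$. In the top degree,
corestriction induces an isomorphism from the coinvariants
(\cite[(3.3.11)]{NSW}). So $\Br(L)[p^N]_\Gamma\simeq\Br(K)[p^N]$, and we
obtain $\eta$ with
$$\eta\big(\cores_{L/K}(\langle f\rangle_N,g)\big)=\tau(s(f,g)).$$

By (\ref{cores}), $\chi=\cores_{L/K}\langle f\rangle_N$ for some $f$. Let
$a\in K$ represent $\tau(\lambda(f))$. For $g\in K^\times$, the projection
formula and (\ref{estimates})(b) give
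$$\eta(\chi,g)=\tau(\lambda(f)\mu(g))=a\,\theta g/g .$$
Since $\theta\lambda(f)=\partial\mu(f)$, part (c) of (\ref{estimates}) gives
$\theta a\in p^{N-C}\OO_K$.

Let $\chi$ be the restriction of $\chi_{b,N}$. By the double coset formula
and \eqref{twist}, we may take $f=\prod_i(\beta_N-\zeta^i)^{i'}$, where $i$
runs over representatives of $(\Z/p^N)^\times/\Gamma$ and $ii'\equiv1$ modulo
$p^N$. Then $\lambda(f)=z\sum_i\zeta^i/(\zeta^i-\beta_N)$. So we may take
$$a=p^{1-N}\sum_\xi\frac{\xi}{\xi-\beta_N},$$
where $\xi$ runs over the primitive $p^N$-th roots of unity. The identity
$\sum_{\xi^n=1}\xi/(\xi-\beta)=n/(1-\beta^n)$, for $n=p^N$ and $n=p^{N-1}$,
shows that $a=a_b$. The same computation applies to $b^p$.
\end{proof}

\section{Cyclic splitting fields}

We combine the two previous sections, first over the fields of
(\ref{fields}) and then over arbitrary discretely valued fields.

\begin{theorem}\label{local}
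Let $K$ be as in (\ref{fields}). Let $x\in\OO_K^\times$ have residue
$\bar t^{\,p^n}$ for some $n\geq0$. Then $\alpha_r$ has no cyclic splitting
field over $K$ for all sufficiently large $r$. In case (U) with $x=t$, this
holds for all $r\geq3$.
\end{theorem}

\begin{proof}
Let $\mm$ be the maximal ideal of $\OO_K$. Write
$$x-\omega=(t-\omega_1)^{p^n}u_1,\qquad x-\omega'=(t-\omega_2)^{p^n}u_2,$$
with $\omega_i\in W$ and $u_i\in1+\mm$. The residues of $\omega_1$ and
$\omega_2$ are distinct. If $x=t$, we take $u_1=u_2=1$. Let $w$ be as in
\eqref{w} and put
$$U=a_b\log u_1+a_{b^p}\log u_2,\qquad V=p^nw+\theta U .$$
These elements do not depend on $r$ or $N$. By \eqref{alpha} and
(\ref{symbol}), $\eta(\alpha_r)=p^{N-r}V$ whenever $N\geq r$.

We take coordinates with respect to the basis $\pi^i$,
$0\leq i<[k:k_0]$, of $\OO_K$ over $\OO$. The derivation $\theta$ acts on
each coordinate separately. The coefficient of $1$ in $V$ has the form
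$p^nw+\theta U_0$. By (\ref{dwork})(a) and (\ref{ratio}), its image under
$\psi^m$ is nonzero for large $m$. Hence $V\neq0$.

Suppose that $\alpha_r=(\chi,g)$ with $\chi$ of $p$-power order. Choose
$N\geq r$ as in (\ref{fields}) with $p^N\chi=0$. By (\ref{symbol}), there is
an $a\in K$ with
$$a\,\theta g/g\equiv p^{N-r}V,\qquad\theta a\equiv0\pmod{p^{N-C}\OO_K}.$$
Assume that $r>C+v(V)$. Then $v(a\,\theta g/g)=N-r+v(V)$. Put
$e=p^{N-r}/a$. Since $\theta g/g\in\OO_K$, we obtain
\begin{equation}\label{three}
\begin{gathered}
v(e)\geq-v(V),\qquad v(\theta e/e)\geq v(e)+r-C,\\
v(\theta g/g-eV)\geq v(e)+r-C .
\end{gathered}
\end{equation}

First consider case (U) with $x=t$ and $r\geq3$. Here $C=1$ and $V=w$ is a
unit, so \eqref{three} holds. Write $e=p^je_1$ with $j\geq0$ and
$e_1\in\OO^\times$. Then $\theta g/g=p^jh$ with $\bar h=\bar e_1\bar w$. Also
$\theta e_1\in p^{j+2}\OO$, so $\bar e_1\in\kk^{p^{j+2}}$ by
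(\ref{dwork})(b). Multiplying $g$ by a power of $p$ does not change
$\theta g/g$. Thus we contradict (\ref{key}) with $y=0$ and $m=j$.

Now consider the general case. We have $e\,\theta U=\theta(eU)-U\theta e$. By
\eqref{three}, once $r$ exceeds a bound depending only on $C$, $n$, $U$ and
$V$, both $U\theta e$ and $\theta g/g-eV$ lie in $p^{n+1}e\,\OO_K$. Write
$g=g_1g_0u$ with $g_1\in k^\times$, $g_0\in\OO^\times$ and $u\in1+\mm$, and
put $Y=\log u-eU$. Then
\begin{equation}\label{leading}
\theta g_0/g_0+\theta Y\equiv p^new\pmod{p^{n+1}e\,\OO_K}.
\end{equation}
The logarithm is bounded on $1+\mm$, and $v(e)\geq-v(V)$. So
$Y\in p^{-B}\OO_K$ for an integer $B\geq0$ which is independent of $r$, $N$,
$\chi$ and $g$.

Write $p^ne=p^j\pi^ie_1$ with $j\in\Z$, $0\leq i<[k:k_0]$ and
$e_1\in\OO_K^\times$. Then
$$n-v(V)-1\leq j\leq n+v(e).$$
Take the coefficient of $\pi^i$ in \eqref{leading}. We get
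$$\theta g_2/g_2+\theta y=p^jh,\qquad y\in p^{-B}\OO,\quad
h\in\OO^\times,\quad\bar h=\bar e_1\bar w,$$
where $g_2=g_0$ if $i=0$ and $g_2=1$ otherwise.

Let $m=\max(0,j+B+1)$. By \eqref{three}, $v(\theta e_1)\geq j-n+r-C$. Since
$j$ is bounded below, this is at least $m+2$ once $r$ exceeds a bound
independent of $N$, $\chi$ and $g$. The coefficient of $1$ in $e_1$ has
residue $\bar e_1$, and (\ref{dwork})(b) applied to it gives
$\bar e_1\in\kk^{p^{m+2}}$. This contradicts (\ref{key}).
\end{proof}

\begin{theorem}\label{main}
Let $F$ be a field of characteristic zero with a discrete valuation of
residue characteristic $p$. Let $x\in F$ be a unit whose residue is not a
$p^{\rm th}$ power. Then $\alpha_r$ has no cyclic splitting field over $F$ for
all sufficiently large $r$. If $p$ is odd and is a parameter of $F$, this
holds for all $r\geq3$.
\end{theorem}

\begin{proof}
The element $x$ is transcendental over $\Q$, since $\bar x$ is
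transcendental over $\F_p$. A class with a cyclic splitting field has one
over every field extension, so we may enlarge $F$.

Extend $\bar x$ to a $p$-basis of the residue field. Adjoin all $p$-power
roots of the other elements of this basis, and take a separable closure.
The resulting field $\kk_1$ has $p$-basis $\{\bar x\}$. Choose a complete
discretely valued extension $F_1$ of $F$ with the same parameter and with
residue field $\kk_1$. If $p$ is odd and is a parameter, then $F_1$ is in
case (U) with $t=x$, and (\ref{local}) applies.

In general, let $\kappa=\bigcap_n\kk_1^{p^n}$ and let $k_0\subset F_1$ be the
fraction field of $W(\kappa)$. By Epp's theorem (\cite{E},
\cite[Tag 09F9]{St}), there is a finite extension $k/k_0$ such that a
parameter of $k$ is a parameter of $K=kF_1$. The residue field $\kk$ of $K$
is finite over $\kk_1$, so $\kk=\kk_1^{1/p^n}$ for some $n$. Choose a Cohen
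subring $\OO$ of $\OO_K$. It contains $W(\kappa)$, and
$\OO_K=\OO_k\otimes_{W(\kappa)}\OO$. Let $t\in\OO$ lift $\bar x^{1/p^n}$.
After adjoining $\zeta_2$ to $k$, we are in case (R), and (\ref{local})
applies again.
\end{proof}

\section{Counterexamples}

In this section we deduce Theorem \ref{intro1}.

\begin{cor}\label{complete}
Let $K$ be a complete discretely valued field of residue characteristic
$p$. Every $p$-primary class in $\Br(K)$ has a cyclic splitting field if and
only if ${\rm char}(K)=p$ or the residue field of $K$ is perfect.
\end{cor}

\begin{proof}
If ${\rm char}(K)=p$, cyclic splitting fields exist by Albert's theorem
(\cite[Chapter VII, Theorem 31]{A}). Suppose that the residue field is
perfect. Its Brauer group has no $p$-torsion. By Witt's theorem
(\cite[Chapter XII, \S3]{Se}), every $p$-primary class is then of the form
$(\chi,\pi)$ with $\chi$ unramified and $\pi$ a parameter. The converse is
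(\ref{main}).
\end{proof}

In particular, there are algebras with no cyclic splitting field over the
two dimensional local field $\Q_p\{\!\{x\}\!\}$ and over each of its finite
extensions.

\begin{cor}\label{c2}
Let $F$ be the function field of a curve over a finite extension of
$\Q_p^{\rm nr}$. Then $F$ is a $C_2$ field, and there is a central division
algebra $D$ over $F$ of $p$-power degree such that no matrix ring over $D$
is cyclic. If $p$ is odd and $F=\Q_p^{\rm nr}(x)$, one can take $D$ similar to
a tensor product of two cyclic algebras of degree dividing $p^3$.
\end{cor}

\begin{proof}
The field $\Q_p^{\rm nr}$ is $C_1$, and hence $F$ is $C_2$ (\cite{L}). Write
$F$ as a finite extension of $\Q_p^{\rm nr}(x)$ and extend the Gauss valuation
to $F$. The residue field is finite over $\overline{\F}_p(x)$, hence
imperfect. So (\ref{main}) applies. For the last assertion take $\alpha_3$,
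and note that $E\subset\Q_p^{\rm nr}$.
\end{proof}

\begin{cor}\label{noeth}
Let $A$ be a Noetherian local domain of mixed characteristic $(0,p)$ and
dimension at least two, with fraction field $F$. Then some $p$-primary class
in $\Br(F)$ has no cyclic splitting field.
\end{cor}

\begin{proof}
Let $\mathfrak p$ be a minimal prime over $pA$. It has height one, so it is
not maximal. The fraction field of $A/\mathfrak p$ therefore has a nontrivial
discrete valuation, and is imperfect. By the Krull--Akizuki theorem, $F$ has
a discrete valuation whose residue field is a finite extension of this
field. That residue field is again imperfect, and (\ref{main}) applies.
\end{proof}

For $A=W(\overline{\F}_p)[[x]]$, this shows that the cyclicity theorem of
\cite{FS} and \cite{CTOP} does not extend to degrees divisible by the
residue characteristic, even up to Brauer equivalence.

\end{document}
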